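\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Fibrations over weakly strained spaces and surfaces]{Fibrations of collapsing Alexandrov spaces over weakly strained spaces and surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C20, 53C23}
\keywords{Alexandrov spaces, collapse, fibration, extremal subsets, weak strainers}

\begin{abstract}
Let $n$-dimensional Alexandrov spaces $M_j$ with a common lower curvature bound converge to a compact space $X$ of dimension $k$.
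We prove that $M_j$ is a locally trivial fibration over $X$ for large $j$ in two cases: when every space of directions of $X$ contains $k+1$ pairwise obtuse directions, and when $k=2$ and $X$ has no proper extremal subsets.
This solves two problems of Fujioka and proves Perelman's fibration conjecture for limits of dimension at most two.
We also show that Perelman's fibration theorem for regular maps survives all perturbations with small Lipschitz constant.
It follows that Yamaguchi's almost Lipschitz submersion is itself a locally trivial fibration.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $M_j$ be $n$-dimensional Alexandrov spaces with curvature $\ge\kappa$ converging to a compact Alexandrov space $X$ of dimension $k\le n$, and let $\pi_j:M_j\to X$ be Gromov--Hausdorff approximations realizing the convergence.
One would like to know when $\pi_j$ can be replaced by a locally trivial fibration.
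Singular fibers may appear over the extremal subsets of $X$ (\cite{PP}).
When there are none, Perelman \cite{P3} obtained the exact homotopy sequence that a fibration would have, and he proposed the following.

\begin{conj}[\cite{P3}]\label{conj}
If $X$ has no proper extremal subsets, then $M_j$ is a fiber bundle over $X$ for large $j$.
\end{conj}

For $k=n$ this is contained in the stability theorem (\cite{P1}, \cite{K}).
For $k<n$, Yamaguchi \cite{Y1} proved it when $M_j$ and $X$ are Riemannian manifolds.
For general $M_j$, and $X$ consisting of $(k,\delta)$-strained points with $\delta$ small, he constructed an almost Lipschitz submersion $M_j\to X$ and conjectured that it is locally trivial (\cite{Y2}).
Rong and Xu \cite{RX} confirmed this when the fibers are manifolds, and the map is always a Hurewicz fibration (\cite{XY}).
Fujioka \cite[1.2]{F1} proved local triviality when the volumes of the spaces of directions of $M_j$ are large compared with $\delta$.
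Recently Jiang and Yao \cite{JY} removed this volume assumption, for $M_j$ without boundary.
They showed that Fujioka's map is a bundle map if $X$ is Riemannian, and for $(k,\delta)$-strained $X$ they constructed a new almost Lipschitz submersion, through a smoothing of $X$, that is a bundle map.

In all these results $X$ is almost Euclidean at each point.
A point $p\in X$ is called \emph{weakly $k$-strained} if $\Sigma_p$ contains $k+1$ directions with pairwise angles $>\pi/2$.
Fujioka \cite{F2} allowed finitely many such points in an otherwise $(k,\delta)$-strained space, for $M_j$ Riemannian or satisfying the volume assumption.
He asked for a fibration theorem when all points are only weakly $k$-strained, and when $X$ is a surface without proper extremal subsets (\cite[Problems 1.3, 1.4]{F2}).
We solve both problems, for arbitrary Alexandrov spaces $M_j$.

\begin{thm}\label{thm:weak}
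Suppose every point of $X$ is weakly $k$-strained.
Then for large $j$ there are locally trivial fibrations $f_j:M_j\to X$ with $\sup_x|f_j(x)\pi_j(x)|\to0$.
They are $L$-Lipschitz and $L^{-1}$-open for some $L$ independent of $j$.
\end{thm}

\begin{thm}\label{thm:surf}
The same conclusion holds if $k=2$ and $X$ has no proper extremal subsets, that is, if every $\Sigma_p$ is a circle of length $>\pi$.
Hence Conjecture \ref{conj} is true for $k\le2$.
\end{thm}

We also obtain Yamaguchi's conjecture in its original form.

\begin{thm}\label{thm:yam}
In the setting of Yamaguchi's theorem \cite[0.2]{Y2}, with $\delta$ less than a constant depending only on $n$ and $\kappa$, the almost Lipschitz submersions constructed in \cite{Y2} and \cite{F1} are locally trivial fibrations.
\end{thm}

\begin{rem}\label{rem:sharp}
Neither the number $k+1$ nor the angle $\pi/2$ in Theorem \ref{thm:weak} can be lowered.
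Let $2\le k<n$.
The boundaries of thin neighborhoods of a flat disk $D^k\subset\R^{n+1}$ are spheres collapsing to $D^k$, and they do not fiber over it.
The space of directions at a point of $\partial D^k$ is a hemisphere.
It contains $k$ directions with pairwise angles $>\pi/2$, and also $k+1$ directions with pairwise angles $\ge\pi/2$.
However, the hypothesis of Theorem \ref{thm:weak} is stronger than the absence of extremal subsets, and we do not settle Conjecture \ref{conj} for $k\ge3$.
\end{rem}

The proof of Theorem \ref{thm:weak} has three ingredients.
The first is that a map whose difference from a regular map has small Lipschitz constant is a topological submersion (Theorem \ref{thm:pert}).
Such perturbations were introduced in \cite{F1}.
We avoid the volume assumption made there by applying the Baire category theorem to the set where the conclusion fails.
The second is that lifted distance functions are almost constant along the fibers of a lifted chart, at every scale (Lemma \ref{lem:vert}).
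So at every scale two lifted charts differ approximately by a bi-Lipschitz map of $\R^k$.
This map need not be close to a linear one, so the charts cannot be glued by averaging.
The third ingredient is a gluing procedure based on Sullivan's deformation of bi-Lipschitz embeddings \cite{Su}.

At a point of a surface with cone angle in $(\pi,3\pi/2]$ there is no regular distance map to $\R^2$.
For Theorem \ref{thm:surf} we use instead the first Fourier coefficient of a cyclic family of distance functions.

After fixing notation in \S\ref{sec:note} and recalling known results in \S\ref{sec:pre}, we prove the perturbation theorem and Theorem \ref{thm:yam} in \S\ref{sec:pert}.
The form of Sullivan's theorem that we need is proved in \S\ref{sec:iso}.
In \S\ref{sec:con} we construct a fibration from suitable charts.
These charts are produced in \S\ref{sec:weak} for Theorem \ref{thm:weak} and in \S\ref{sec:surf} for Theorem \ref{thm:surf}.

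\section{Notation and conventions}\label{sec:note}

Alexandrov spaces may have boundary.
We write $d_a=|a\,\cdot\,|$, and $g'(\xi)$ for a directional derivative.
The symbol $a'$ denotes the direction of a shortest path to $a$.
Small and large positive constants are denoted by $c$ and $C$.
A map $f$ on $U$ is \emph{$c$-open} if $f(\bar B(x,r))\supset\bar B(f(x),cr)$ whenever $\bar B(x,r)\subset U$.

A \emph{family} $f_q:U\to\R^k$, $q\in Q$, is a continuous map on $U\times Q$, where $Q$ is a compact cube.
It is \emph{$\delta$-near} a map $g$ if every $f_q-g$ is $\delta$-Lipschitz.
In \S\ref{sec:pert}, and when applying its results, $\R^k$ has the maximum norm.
A compact set $\mathcal N$ with a specified boundary is called a \emph{cone} if it is homeomorphic, relative to the boundary, to the closed cone over $\partial\mathcal N$.
The cone over the empty set is a point.

From \S\ref{sec:con} on we drop the index $j$.
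Since $X$ is an ANR, we may assume that $\pi:M\to X$ is a continuous $\mu$-approximation, where $0<\mu=\mu_j\to0$.
Put $\hat U=\pi^{-1}(U)$, and for $a\in X$ fix $\hat a\in M$ with $|\pi(\hat a)a|\le\mu$.
If $\varphi$ is built from the functions $d_a$, then $\hat\varphi$ is built in the same way from the $d_{\hat a}$.
Constants do not depend on $j$, statements are meant for large $j$, and $o(1)$ tends to $0$ as $j\to\infty$, uniformly in the points considered.

\section{Preliminaries}\label{sec:pre}

We refer to \cite{BGP} and \cite{Pe} for the basic theory.

\subsection{Topological submersions}

An \emph{MCS-space} is defined by induction on the dimension as a space that is locally an open cone over a compact MCS-space.
We call a map $p:E\to P$ \emph{submersive} at $x$ if a neighborhood of $x$ is homeomorphic over $P$ to $F\times P'$, where $F$ is an MCS-space and $P'\subset P$ is open.
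This condition is open and is preserved by pullbacks.
If $(p,h):E\to P\times\R$ is submersive, so is $p$.
A family is submersive at $(x,q)$ if the map $(x,q)\mapsto(f_q(x),q)$ is.

\begin{thm}[{\cite[6.9, 6.14]{Si}; cf.\ \cite[\S4]{K}}]\label{thm:sieb}
A proper submersive map between locally compact metric spaces is a locally trivial fibration.
More generally, if $p$ is proper and submersive on $\{h\le0\}$ and $(p,h)$ is submersive along $\{h=0\}$, then the pair $(\{h\le0\},\{h=0\})$ is locally trivial over $P$.
\end{thm}

For the second assertion, one trivializes $(p,h)$ near $\{h=0\}$ and extends this product chart by the union lemma \cite[6.9]{Si}.

\subsection{Regular maps}\label{sec:reg}

An \emph{admissible function} is a finite sum $g=\sum\lambda_\alpha\phi_\alpha\circ d_{a_\alpha}$, where $\lambda_\alpha\ge0$, $\sum\lambda_\alpha\le1$, and $\phi_\alpha$ is smooth with $0\le\phi_\alpha'\le1$.
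We consider it away from the points $a_\alpha$, where it is semiconcave.
Positive constant factors needed for the normalization will be suppressed.
At a point $x$ we have $g'=-\sum c_\alpha\cos|A_\alpha\,\cdot\,|$, where $A_\alpha\subset\Sigma_x$ is the set of all directions to $a_\alpha$.
If similarly $h'=-\sum e_\beta\cos|B_\beta\,\cdot\,|$, put
\[\langle g,h\rangle_x=\sum c_\alpha e_\beta\cos|A_\alpha B_\beta|.\]
This is upper semicontinuous in $x$.

A map $g=(g_1,\dots,g_k)$ with admissible components is \emph{$(\varepsilon,\delta)$-regular} at $x$ if $\langle g_i,g_l\rangle_x<\delta$ for $i\ne l$ and some $\xi\in\Sigma_x$ satisfies $g_i'(\xi)>\varepsilon$ for all $i$.
Here $0<\varepsilon<1$.
Taking a point $w$ in the interior of a shortest path with direction close to $\xi$, we get $\langle g_i,d_w\rangle<-\varepsilon$ near $x$.
In particular the condition is open.
We use the following facts about an $n$-dimensional Alexandrov space.

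\begin{enumerate}
\item[(R1)] If $g$ is $(\varepsilon,0)$-regular at $x$, then $k\le n$ and $g$ is submersive at $x$.
This is Perelman's fibration theorem (\cite{P2}, \cite[6.8]{K}).
It needs no volume assumption.
\item[(R2)] If $\langle h,g_i\rangle_x<-\varepsilon$ for an admissible $h$ and all $i$, then some $\xi$ satisfies $g_i'(\xi)>\varepsilon$ for all $i$.
An $(\varepsilon,\delta)$-regular map with $\delta<c(n,\varepsilon)$ is $c(n,\varepsilon)$-open (\cite[5.4]{F1}, \cite[\S5]{F2}).
\item[(R3)] If $\delta<c(n,\varepsilon)$, there are no $n+2$ directions $\xi_1,\dots,\xi_{n+2}$ at a point with pairwise angles $>\pi/2-\delta$ and with $|\xi_1\xi_i|>\pi/2+\varepsilon$ for $i\ge3$ (\cite[2.2]{P1}, \cite[3.6]{F1}).
\item[(R4)] Given $\xi\in\Sigma_x$ and $\nu,A>0$, there is a function $\frac1N\sum_{\alpha=1}^N\phi\circ d_{a_\alpha}$ that is $(-A)$-concave near $x$, such that $\phi'(|a_\alpha x|)=1$ and all directions from $x$ to the $a_\alpha$ lie in $B(\xi,\nu)$ (\cite[3.6]{P2}; see the proof of \cite[7.1.1]{Pe}).
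\end{enumerate}

\subsection{Radial curves}

Radial curves replace the extension of geodesics (\cite[\S3]{Pe}).
For $0<|xy|\le t$, let $R_t(x,y)$ be the image of $y$ under the gradient flow of $d_x^2/2$ at time $\log(t/|xy|)$.
For $|xy|\ge t$ put $R_t(x,y)=y$.
By \cite[2.1.5]{Pe}, $R_t$ is continuous on the set of pairs $x\ne y$.

\begin{lem}\label{lem:rad}
Let $0<|xy|\le t\le1$ and $z=R_t(x,y)$.
Then $|yz|\le t-|xy|$, and for $|ax|\ge\ell\ge10t$,
\[\frac{d_a(z)-d_a(x)}t\le\frac{d_a(y)-d_a(x)}{|xy|}+C(\kappa,\ell)\,t.\]
\end{lem}

\begin{proof}
The curve $z_s=R_s(x,y)$, $s\ge|xy|$, has velocity $s^{-1}|xz_s|\nabla d_x$.
Hence $|xz_s|\le s$ and its speed is at most $1$.
At $z_s$ we have
\[d_a'(\nabla d_x)\le-d_x'(a')\le\cos\tilde\angle az_sx\le\frac{d_a(z_s)-d_a(x)}{|xz_s|}+C|xz_s|.\]
Therefore $(d_a(z_s)-d_a(x))/s-Cs$ is nonincreasing.
\end{proof}

\section{Perturbations of regular maps}\label{sec:pert}

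In this section $U$ is an open subset of an $n$-dimensional Alexandrov space $M$.

\begin{thm}[cf.\ {\cite[5.2]{F1}}]\label{thm:pert}
For every $\varepsilon>0$ there is $\delta=\delta(n,\varepsilon)>0$ such that, if $g:U\to\R^k$ is $(\varepsilon,\delta)$-regular on $U$, then every family $\delta$-near $g$ is submersive.
\end{thm}

As in \cite{P1}, we argue by reverse induction on $k$.
The first lemma provides the additional coordinate.

\begin{lem}\label{lem:conical}
Let $U$ be relatively compact, let $g_1,\dots,g_l$ be admissible near $\bar U$, and let $\eta>0$ be small.
There are relatively closed sets $E_1,E_2,\dots$ covering $U$ and numbers $r_m>0$ with the following property.
Suppose $s\in E_m$, $x\in U$, $0<|sx|<r_m$, and $|g_i(x)-g_i(s)|\le\eta|sx|$ for all $i$.
Then, with absolute constants:
\begin{enumerate}
\item $\langle g_i,d_s\rangle_x<C\sqrt\eta$ for all $i$;
\item if a direction at $x$ increases some of the $g_i$ at a rate $>\varepsilon$, and $\eta<c\varepsilon$, then some direction increases these $g_i$ and $d_s$ at a rate $>\varepsilon/4$;
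\item for all $z$ close to $s$, the function $d_z-d_s$ is $C\sqrt\eta$-Lipschitz on a fixed neighborhood of $x$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E_m$ consist of those $s\in U$ such that for every $x$ with $0<|sx|<1/m$ there is $b\in M$ with
\[|xb|\le(1+\eta)|sx|,\quad|sb|\ge(2-\eta)|sx|,\quad|g_i(b)-2g_i(x)+g_i(s)|\le\eta|sx|.\]
These sets are closed in $U$.
They cover $U$, because the blow-ups at $s$ converge to the tangent cone and the rescaled $g_i$ converge to homogeneous functions.

Take $r_m\le1/m$ small, and let $s$, $x$ be as in the statement.
Semiconcavity gives $g_i'(s')>-3\eta$ and $g_i'(b')>-3\eta$ at $x$.
Also $\tilde\angle sxb>\pi-C\sqrt\eta$, so the set of directions from $x$ to $s$ has diameter $<C\sqrt\eta$.
This proves (1).

Let $\xi$ be the direction in (2), and let $\zeta\in T_x$ be a midpoint of $\xi$ and $2b'$.
Then $|\zeta|\le3/2$.
Differentials are concave on $T_x$, so $g_i'(\zeta)>(\varepsilon-6\eta)/2$ and $d_s'(\zeta)>(1-C\eta)/2$.
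This proves (2).

Finally, $\tilde\angle zyb>\pi-C\sqrt\eta$ for $z$ near $s$ and $y$ near $x$.
Triangles in $\Sigma_y$ have perimeter at most $2\pi$, so all directional derivatives of $d_z+d_b$ at $y$ are bounded by $C\sqrt\eta$.
This proves (3).
\end{proof}

Fix a family $f_q$, $q\in Q$.
Call a pair $(x,s)\in U\times M$ \emph{transversal} if there are neighborhoods $U_x$ of $x$ and $U_s$ of $s$ such that, for every cube $Q'$ and every continuous map $(q,\sigma):Q'\to Q\times U_s$, the family $(f_{q(\omega)},d_{\sigma(\omega)})$, $\omega\in Q'$, is submersive on $U_x$.
The transversal pairs form an open set.
Let $S$ be the set of $x\in U$ such that $f$ is not submersive at $(x,q)$ for some $q$.
It is closed in $U$, since $Q$ is compact.

The next lemma says that if $S\neq\emptyset$, then some fiber meets a small ball in a set that is not a cone.

\begin{lem}\label{lem:baire}
Let $f$ be $\eta/2$-near a map $g:U\to\R^k$, and assume
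\begin{itemize}
\item[(H)] $U$ is the union of relatively closed sets $E_1,E_2,\dots$, and there are $r_m>0$ such that $(x,s)$ is transversal whenever $s\in E_m$, $0<|sx|<r_m$ and $|g(x)-g(s)|\le\eta|sx|$.
\end{itemize}
If $S\ne\emptyset$, there are $p\in S$ and $0<\rho<R$ with $\bar B(p,5R)\subset U$ for which the following holds.
Normalize $g(p)=f_q(p)=0$ and put
\[S_0=S\cap\bar B(p,5R),\qquad T=\{(q,v)\mid v\in f_q(S_0)\}.\]
For $|v|\le\rho$ and $|pz|\le\rho$, let $\mathcal N(q,v,z)=f_q^{-1}(v)\cap\bar B(z,2R)$, with boundary given by $d_z=2R$.
\begin{enumerate}
\item $S_0\subset E_m$ for some $m$ with $r_m>10R$, and $|g(x)-g(s)|\ge\eta|xs|$ on $S_0$.
\item $\mathcal N(q,0,p)$ is a cone.
\item The homeomorphism type of $(\mathcal N,\partial\mathcal N)$ is constant along any path of triples $(q,v,z)$ such that $(q,v)$ stays outside $T$.
The same holds if $q$ is constant and the single map $f_q$ is submersive.
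\item There are $(q,v)\notin T$, with $v$ arbitrarily small, such that $\mathcal N(q,v,p)$ is not a cone.
\end{enumerate}
\end{lem}

\begin{proof}
Baire's theorem applied to $S$ gives $p$, $R$ and $m$ as in (1).
If $(x,s)$ is transversal, then $x\notin S$.
So (H) gives the inequality in (1), and each $f_q$ is injective on $S_0$.
By (H) again,
\begin{equation}\label{eq:trans}
(x,s)\text{ is transversal if }s\in S_0,\ x\in\bar B(p,5R)\setminus\{s\},\ f_q(x)=f_q(s)\text{ for some }q.
\end{equation}
For $s=p$, this and Theorem \ref{thm:sieb} give (2).
By compactness we can choose $\rho$ so that $(x,z)$ is transversal for all $x\in\partial\mathcal N(q,v,z)$.
Then (3) follows from the second part of Theorem \ref{thm:sieb}.

Suppose (4) is false.
We show that $p\notin S$.
Let $\Omega=Q\times[-\rho',\rho']^k$ with $\rho'$ small, and put $Z_\omega=f_q^{-1}(v)$ for $\omega=(q,v)$.
For $\omega\in T$, the set $Z_\omega\cap S_0$ is a single point $\sigma(\omega)$.
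It depends continuously on $\omega$ and equals $p$ on $Q\times\{0\}$.
Since $M$ is an ANR, for small $\rho'$ we can extend $\sigma$ to a continuous map $\Omega\to B(p,\rho)$.

Consider the points $x\in Z_\omega\cap\bar B(\sigma(\omega),3R)$ for which $(x,\sigma(\omega))$ is not transversal.
Their greatest distance from $\sigma(\omega)$, taken to be $0$ if there are none, is upper semicontinuous in $\omega$.
It vanishes on $T$ by \eqref{eq:trans}.
So it is bounded above by a continuous function $r(\omega)$ vanishing exactly on $T$.
Decreasing $\rho'$, we assume $r<R$.

The map $(x,\omega)\mapsto(\omega,|x\sigma(\omega)|)$, where $x\in Z_\omega$, is proper and submersive over the contractible set $\{(\omega,t)\mid r(\omega)<t<3R\}$.
Fix a trivialization, with fiber $\Lambda$.
For $\omega\notin T$ put $C_\omega=Z_\omega\cap\bar B(\sigma(\omega),2r(\omega))$.
It differs from $\mathcal N(\omega,\sigma(\omega))$ by a collar, so it is a cone by (3) and our assumption.
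By Theorem \ref{thm:sieb}, the pairs $(C_\omega,\partial C_\omega)$ form a bundle over $\Omega\setminus T$, whose boundary is already trivialized.
Homeomorphisms of $\Lambda$ extend by coning, so the structure group reduces to the group of homeomorphisms of the cone over $\Lambda$ that fix $\Lambda$.
This group is contractible by the Alexander trick.
Hence the trivialization of the boundary extends over all $C_\omega$.

Combine the two trivializations, and send the vertex to $\sigma(\omega)$ when $\omega\in T$.
This gives a bijection over $\Omega$,
\[\bigl(\Lambda\times[0,2R]/\Lambda\times\{0\}\bigr)\times\Omega\longrightarrow\{(x,\omega)\mid x\in\mathcal N(\omega,\sigma(\omega))\}.\]
It maps the subcone of radius $t$ into $\bar B(\sigma(\omega),\max\{t,2r(\omega)\})$, so it is continuous also at the vertices over $T$.
By compactness it is a homeomorphism.
Thus $f$ is submersive at $(p,q)$ for every $q$, a contradiction.
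\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pert}]
The statement is local, so we may assume $\langle g_i,d_w\rangle<-\varepsilon$ on $U$ for some $w$.
Put $\tilde g_i=g_i+(\delta/\varepsilon)d_w$.
For $\delta\ll\varepsilon^2$ and $i\neq l$ we have $\langle\tilde g_i,\tilde g_l\rangle<\delta-2\delta+\delta^2/\varepsilon^2<0$, and $w'$ increases all $\tilde g_i$.
By (R1), $\tilde g$ is submersive and $k\le n$.
In particular there is nothing to prove for $k>n$.

Let $\delta'$ be the constant for $k+1$ and $\varepsilon/4$.
Choose $\eta$ small in terms of $\delta'$ and $\varepsilon$, and then $\delta\ll\varepsilon^2\eta$.
Enlarge the given family $f_t$ to
\[f_{(t,\lambda)}=(1-\lambda)\tilde g+\lambda f_t,\qquad\lambda\in[0,1].\]
This family is $\eta/2$-near $\tilde g$.
Lemma \ref{lem:conical}, applied to $g$ and $2\eta$, and the induction hypothesis show that (H) holds for $\tilde g$.

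Suppose $S\ne\emptyset$, and take $((t,\lambda_0),v)\notin T$ as in Lemma \ref{lem:baire}(4), with $|v|\le\rho/3$.
By Lemma \ref{lem:baire}(1), the map $\tilde g(s)\mapsto f_t(s)-\tilde g(s)$ is $1/2$-Lipschitz on $\tilde g(S_0)$.
Extend it to a $1/2$-Lipschitz map $e:\R^k\to\R^k$.
The maps $P_\lambda=\id+\lambda e$ are homeomorphisms fixing $0$, and $P_\lambda\circ\tilde g=f_{(t,\lambda)}$ on $S_0$.
Hence the path
\[\lambda\mapsto\bigl((t,\lambda),\,P_\lambda P_{\lambda_0}^{-1}(v)\bigr)\]
avoids $T$, and its second component has norm at most $3|v|$.
Follow it to $\lambda=0$, where the map is $\tilde g$, and then move the second component to $0$.
By Lemma \ref{lem:baire}(2),(3), the set $\mathcal N((t,\lambda_0),v,p)$ is a cone.
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:yam}]
Let $f$ be either map.
By \cite[Theorem 4.1 and Remark 4.3]{F1}, $\varphi\circ f$ is locally $\varkappa(\delta)$-near $\hat\varphi$, where $\varkappa(\delta)\to0$ as $\delta\to0$.
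Here $\varphi$ is a strainer chart of $X$, and $\hat\varphi=(d_{\hat a_1},\dots,d_{\hat a_k})$ comes from a $(k,\varkappa(\delta))$-strainer $\{(\hat a_i,\hat b_i)\}$.
By (R2) with $h=\frac1k\sum d_{\hat b_i}$, the map $\hat\varphi$ is $(1/(2k),\varkappa(\delta))$-regular.
So $f$ is submersive by Theorem \ref{thm:pert}.
It is proper, and Theorem \ref{thm:sieb} applies.
\end{proof}

\section{Isotopies of bi-Lipschitz maps}\label{sec:iso}

The following is a version of Sullivan's deformation theorem (\cite{Su}; see also \cite{TV}).
We need Lipschitz dependence on the embedding and a bound for the speed, so we give a proof.
It uses Sullivan's result that for each $k\ge2$ there is a closed hyperbolic $k$-manifold $P$ such that $P$ minus a point immerses smoothly in $\R^k$.
For $k=1$ take a circle.
The supremum distance is denoted by $\|\cdot\|$.

\begin{prop}\label{prop:iso}
For every $K\ge1$ there is $C=C(k,K)$ with the following property.
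Let $D\subset\R^k$ be a closed ball and $\rho>0$.
Consider the $K$-bi-Lipschitz embeddings $h$ of the $C\rho$-neighborhood of $D$ into $\R^k$ with $\|h-\id\|\le\rho$.
There are $C$-bi-Lipschitz homeomorphisms $H(h,t)$ of $\R^k$, $t\in[0,1]$, such that
\begin{gather*}
H(h,0)=H(\id,t)=\id,\qquad H(h,1)=h\ \text{ on }D,\\
\|H(h_1,t_1)-H(h_2,t_2)\|\le C\bigl(\|h_1-h_2\|+\rho|t_1-t_2|\bigr).
\end{gather*}
\end{prop}

\begin{proof}
By scaling, we may take $\rho$ to be a small constant depending on $k$ and $K$, chosen last.
Call a construction $h\mapsto h^*$ \emph{tame} if $\id^*=\id$, each $h^*$ is $C$-bi-Lipschitz, and $\|h_1^*-h_2^*\|\le C\|h_1-h_2\|$.
After slightly shrinking domains, tameness is preserved by composition, inversion, conjugation by a fixed bi-Lipschitz map, and lifting through a fixed immersion.
It is also preserved by patching maps that agree on overlaps of a definite width.
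Indeed, a map that is bi-Lipschitz on all balls of a definite radius, and close enough to the identity, is bi-Lipschitz.

\emph{Step 1: filling in a ball.}
We use a form of the wrapping argument of Edwards (cf.\ \cite{EK}, \cite{Si}).
Let $h$ be an embedding of $S^{k-1}\times(-4,4)$ into $S^{k-1}\times\R$ close to the identity.
Fix piecewise linear homeomorphisms $\beta_\pm$ of $\R$, supported in $(-2,2)$, with $\beta_\pm(s)=s\pm1$ for $|s|\le1/4$ and $\beta_\pm(s)=s$ for $\pm s\le-1/2$.
Near $s=\pm1$, the map
\[(\beta_+h\beta_+^{-1})\circ h^{-1}\circ(\beta_-h\beta_-^{-1})\]
equals the conjugate of $h$ by the translation by $\pm1$.
Extend it from $[-1,1]$ with period $2$, and conjugate by the translation by $-1$.
The result is a periodic homeomorphism equal to $h$ near $s=0$.
Under $(\xi,s)\mapsto e^s\xi$ it commutes with a homothety, so it extends to a bi-Lipschitz homeomorphism of $\R^k$.
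Thus an embedding of an annulus can be tamely modified inside the unit sphere so that it extends over the ball.

\emph{Step 2: compact support.}
Let $h$ be defined on a large fixed ball about $0\in\R^k$.
Lift it through the immersion to $P$ minus a small disk, and fill in the hole by Step 1.
Lift the resulting homeomorphism of $P$ to a homeomorphism $\tilde h$ of the Poincar\'e ball close to the identity, and extend $\tilde h$ to $\R^k$ by the identity.
The hyperbolic displacement is bounded, so the conformal factors at $w$ and $\tilde h(w)$ are comparable.
Hence $h\mapsto\tilde h$ is tame for the Euclidean metric.

We arrange that the center of the Poincar\'e ball lies over a point away from the hole, which the immersion sends to $0$.
Near $0$, the map $\tilde h$ is then conjugate to $h$ by a fixed germ of a diffeomorphism.
Extend this germ to a bi-Lipschitz homeomorphism of $\R^k$ and conjugate back.
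After a fixed rescaling, we obtain a tame construction of a homeomorphism $h^*$ of $\R^k$, supported in a fixed ball, with $h^*=h$ on $[-1,1]^k$.

The Alexander isotopy $w\mapsto t\,h^*(w/t)$ joins $\id$ to $h^*$.
It is uniformly bi-Lipschitz.
It is Lipschitz in $(h,t)$, because $h^*-\id$ is Lipschitz with bounded support.

\emph{Step 3: removing the center.}
For $z\in\R^k$, carry out Step 2 with the origin moved to the point nearest to $z$ in the closed $\sqrt k$-neighborhood of $D$.
This gives homeomorphisms $G_z=G_z(h,t)$ of $\R^k$ with these properties:
they are $C$-bi-Lipschitz, $C$-Lipschitz in $(z,h,t)$, and equal to $\id$ if $t=0$ or $h=\id$;
and for $t=1$,
\begin{equation}\label{eq:center}
G_z(w)=h(w)\quad\text{if $w\in D$ and $|w_i-z_i|\le1$ for all }i.
\end{equation}
In particular $\|G_z-\id\|\le C\rho$.

We eliminate the parameter $z_1$.
Write $G_{z_1}$, suppressing the other parameters.
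Let $\chi:\R\to[0,1]$ be $3$-Lipschitz, equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$.
For $m\in\mathbb Z$ and $0\le i<N$ put
\[A_i(w)=G_{m+i/N}^{-1}\bigl(G_{m+(i+\chi(w_1-m))/N}(w)\bigr).\]
If $N$ is large in terms of $C$, these are uniformly bi-Lipschitz homeomorphisms.
On the slab $m\le w_1\le m+1$ take the map $G_m\circ A_0\circ\dots\circ A_{N-1}$.
For small $\rho$ it equals $G_m$ where $w_1\le m+1/5$, and it telescopes to $G_{m+1}$ where $w_1\ge m+4/5$.
So these maps patch together.
The new family has the same properties as $G_z$, with a larger $C$ and with no condition on $w_1$ in \eqref{eq:center}, since each $A_i$ fixes the points $w$ in question.
Eliminating $z_2,\dots,z_k$ in turn, we obtain $H(h,t)$.
\end{proof}

\section{Construction of the fibration}\label{sec:con}

We return to the sequence $M=M_j\to X$.
For two sequences of maps we write $f\preceq g$ \emph{over} $U\subset X$ if every point of $U$ has a neighborhood $U'$ and a constant $K$ such that
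\[|f(x)f(y)|\le K|g(x)g(y)|+o(1)|xy|\qquad(x,y\in\hat U').\]
We write $f\asymp g$ if also $g\preceq f$.

\begin{dfn}\label{dfn:chart}
Let $V\subset X$ be open, and let the components of $\varphi:V\to\R^k$ be linear combinations of distance functions from points outside $\bar V$.
We call $\varphi$ a \emph{stable chart} if:
\begin{enumerate}
\item[(C1)] $\varphi$ is a bi-Lipschitz open embedding;
\item[(C2)] $d_{\hat a}\preceq\hat\varphi$ over $V\setminus\{a\}$ for every $a\in X$;
\item[(C3)] there are $c,\delta>0$ such that, for large $j$, $\hat\varphi$ is $c$-open on $\hat V$, and every family $\delta$-near $\hat\varphi$ on an open subset of $\hat V$ is submersive.
\end{enumerate}
\end{dfn}

\begin{thm}\label{thm:con}
If $X$ is covered by stable charts, then the conclusion of Theorem \ref{thm:weak} holds.
\end{thm}

By (C2), two stable charts satisfy $\hat\varphi\asymp\hat\psi$ over their common domain.
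Call a sequence of maps $f$ with values in $X$ \emph{compatible} over an open set $U$ if $f\asymp\hat\varphi$ over $U\cap V$ for every stable chart, and if for each compact $A\subset U$ the map $f$ is defined on $\hat A$ for large $j$ and is $o(1)$-close to $\pi$ there.
For example, $\varphi^{-1}\circ\hat\varphi$ is compatible over $V$.

Let $f$ be compatible over $U$, and put $g=\varphi\circ f$ and $u=\hat\varphi$.
For each compact $A\subset U\cap V$ there is $K$ such that on $\hat A$
\begin{equation}\label{eq:equiv}
K^{-1}|u(x)-u(y)|-o(1)|xy|\le|g(x)-g(y)|\le K|u(x)-u(y)|+o(1)|xy|.
\end{equation}
For nearby points this is the definition.
For points at a definite distance it holds because $g$ and $u$ both converge to $\varphi$.

\begin{lem}\label{lem:model}
If $\bar B(x,r)\subset\hat A$, there is a $K$-bi-Lipschitz embedding $\tau:\bar B(u(x),cr)\to\R^k$ such that $|g-\tau\circ u|\le o(1)r$ at all points of $\bar B(x,r)$ where $\tau\circ u$ is defined.
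Here $o(1)$ is uniform in $x$ and $r$.
\end{lem}

\begin{proof}
Suppose not, and take a sequence of counterexamples.
By openness, $u$ has a right inverse $s:\bar B(u(x),cr)\to\bar B(x,r)$, possibly discontinuous.
By \eqref{eq:equiv}, $g\circ s$ is $K$-bi-Lipschitz up to an additive error $o(1)r$, and $|g-g\circ s\circ u|\le o(1)r$.
After translating and rescaling by $1/r$, a subsequence of the maps $g\circ s$ converges uniformly to a $K$-bi-Lipschitz map, by the Arzel\`a--Ascoli argument.
Scaling it back gives $\tau$, a contradiction.
\end{proof}

\begin{lem}\label{lem:fib}
A map $f$ compatible over $X$ satisfies the conclusion of Theorem \ref{thm:weak}.
\end{lem}

\begin{proof}
Work over a compact neighborhood $A$ of a point $p$ in a stable chart.
By \eqref{eq:equiv}, $g$ is uniformly Lipschitz.
Given $x$ and a value $v$ near $g(x)$, apply Lemma \ref{lem:model} with $r=2K|v-g(x)|/c$.
By invariance of domain, the image of $\tau$ contains $B(\tau(u(x)),cr/K)$, and hence $v$.
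So some $y\in\bar B(x,r)$ satisfies $|g(y)-v|\le o(1)r\le|g(x)-v|/2$.
Iterating, we see that $g$ is uniformly open.

For $v$ in a small cube $Q$ about $\varphi(p)$, the fibers $F_v=g^{-1}(v)$ are therefore nonempty, compact, and continuous in the Hausdorff distance.
By \eqref{eq:equiv}, $u$ is $\nu$-Lipschitz on each of them, where $\nu=o(1)$.
Define $e_v:M\to\R^k$ by
\[e_v^i(x)=\min_{y\in F_v}\bigl(u^i(y)+\nu|xy|\bigr).\]
This is a family of $o(1)$-Lipschitz maps, and $e_v=u$ on $F_v$.
Conversely, suppose $x$ is near $\hat p$ and $u(x)=e_v(x)$.
For a point $y\in F_v$ nearest to $x$,
\[|xy|\le C|g(x)-g(y)|\le C|e_v(x)-e_v(y)|+o(1)|xy|\le o(1)|xy|,\]
so $x\in F_v$.
Thus, near $\hat p$, the graph of $g$ is the zero set of the family $u-e_v$.
By (C3) its projection to $Q$ is submersive.
So $f$ is submersive, and Theorem \ref{thm:sieb} applies.
\end{proof}

Theorem \ref{thm:con} now follows by applying the next lemma finitely many times.
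Its proof is a Whitney-type construction in the spirit of \cite{TV}.

\begin{lem}\label{lem:glue}
Let $f$ be compatible over $U$, let $\varphi$ be a stable chart on $V$, and let $U_1\Subset U$ and $V_1\Subset V$ be open.
Then there is a compatible map over $U_1\cup V_1$.
\end{lem}

\begin{proof}
Put $g=\varphi\circ f$, $u=\hat\varphi$ and $d=\operatorname{dist}(\hat U_1,\cdot)$.
Fix $d_0\in(0,1)$ such that the closed $10d_0$-neighborhoods of $U_1$ and $V_1$ lie in $U$ and $V$.
We interpolate between $g$ and $u$ across
\[W=\{x\in\hat V_1\mid0<d(x)<2d_0\}.\]

For $x\in W$, let $\tau_x$ be given by Lemma \ref{lem:model} with $r=d(x)$.
Since $|g-u|=o(1)$, we may take $\tau_x=\id$ when $d(x)>d_0/2$.
Write $D_x(\lambda)=\bar B(u(x),\lambda d(x))$.
Since $u$ is uniformly open and Lipschitz, there is a constant $\lambda_0>0$ such that
\begin{equation}\label{eq:tau}
|\tau_x-\tau_y|\le o(1)d(x)\ \text{ on }D_x(2\lambda_0)\quad\text{if }|xy|\le\lambda_0d(x).
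\end{equation}

For small $\theta>0$, take a maximal set $\{x_\alpha\}\subset W$ with $|x_\alpha x_\beta|\ge\theta\min\{d(x_\alpha),d(x_\beta)\}$, and put $B_\alpha(s)=W\cap B(x_\alpha,s\theta d(x_\alpha))$.
The sets $B_\alpha(1)$ cover $W$.
By the Bishop--Gromov inequality, the indices can be colored with $m=m(n,\kappa)$ colors so that the sets $B_\alpha(2)$ of one color are disjoint.
Put $\lambda_i=8^{-i}\lambda_0$.
As $m$ does not depend on $\theta$, we may fix $\theta$ very small in terms of $\lambda_m$ and the Lipschitz constant of $u$.

Let $W_i$ be the union of the sets $B_\alpha(2-i/m)$ of colors $1,\dots,i$.
Thus $W_0=\emptyset$ and $W_m=W$.
By induction on $i$ we construct maps $\Theta_x:D_x(\lambda_i)\to\R^k$, $x\in W_i$, such that:
\begin{enumerate}
\item[(a)] $\Theta_x$ is $K_i$-bi-Lipschitz, $|\Theta_x-\tau_x|\le o(1)d(x)$, and $\Theta_x=\id$ if $d(x)>d_0$;
\item[(b)] $|\Theta_x-\Theta_y|\le o(1)|xy|$ on the common domain if $|xy|\le10\theta d(x)$.
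\end{enumerate}

Suppose this is done for $i$.
Let $W_i'\subset W_i$ be the same union, with the parameter $2-i/m$ decreased by $1/(2m)$.
Take $\chi:W\to[0,1]$ equal to $1$ on $W_i'$ and to $0$ outside $W_i$, which is $C/d(x_\beta)$-Lipschitz on each $B_\beta(2)$.
Let $\beta$ have color $i+1$, and write $\tau=\tau_{x_\beta}$.
For $x\in B_\beta(2)\cap W_i$, the map $h_x=\tau^{-1}\circ\Theta_x$ is defined on $D_{x_\beta}(\lambda_i/2)$ and is $KK_i$-bi-Lipschitz.
By (a) and \eqref{eq:tau}, it moves points by at most $\rho=o(1)d(x_\beta)$.
Apply Proposition \ref{prop:iso} with this $\rho$ and $D=D_{x_\beta}(\lambda_i/4)$.
Define, on $D_x(\lambda_{i+1})$,
\[\Theta_x^{\rm new}=
\begin{cases}
\Theta_x,&x\in W_i',\\
\tau\circ H(h_x,\chi(x)),&x\in B_\beta(2)\cap W_i,\\
\tau,&x\in B_\beta(2)\setminus W_i.
\end{cases}\]
The formulas agree where two of them apply, and (a) holds.

For $|xy|\ge\theta d(x)/(10m)$, property (b) follows from (a) and \eqref{eq:tau}.
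Two closer points of $W_{i+1}$ lie both in $W_i'$ or both in one $B_\beta(2)$.
In the first case (b) is known.
In the second, Proposition \ref{prop:iso} bounds the difference by
\[C\bigl(\|h_x-h_y\|+\rho|\chi(x)-\chi(y)|\bigr)\le o(1)|xy|,\]
where the first term is omitted if one of the points lies outside $W_i$.
This completes the induction.

On $\hat V_1$, define $g^*=g$ where $d=0$, $g^*(x)=\Theta_x(u(x))$ on $W$, and $g^*=u$ where $d>d_0$.
Then $|g^*-g|\le o(1)d$ where $d<2d_0$.
We check \eqref{eq:equiv} for $g^*$, with a larger $K$, when $0<|xy|<d_0$ and $d(y)\le d(x)$.
If $d(y)>d_0$ it is trivial, so assume $d(x)<2d_0$.
If $|xy|\le\theta d(x)$, then $g^*(y)$ is within $o(1)|xy|$ of $\Theta_x(u(y))$ by (b), and we use (a).
Otherwise $|g^*-g|\le o(1)|xy|$ at both points, and we use \eqref{eq:equiv} for $g$.
Hence $f$ on $\hat U_1$ and $\varphi^{-1}\circ g^*$ on $\hat V_1$ define a compatible map.
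\end{proof}

\section{Charts at weakly strained points}\label{sec:weak}

Property (C2) comes from the following lemma.

\begin{lem}\label{lem:vert}
Let $V\subset X$ be open, and let $a_i\notin\bar V$ be finitely many points such that
\begin{equation}\label{eq:span}
\max_i\bigl(d_{a_i}(y)-d_{a_i}(x)\bigr)\ge c|xy|\qquad(x,y\in V).
\end{equation}
Let $A\subset V$ be compact and $a\notin A$.
Then for all $x,y\in\hat A$,
\[|d_{\hat a}(y)-d_{\hat a}(x)|\le C\max_i\bigl(d_{\hat a_i}(y)-d_{\hat a_i}(x)\bigr)^++C\sqrt\mu\,|xy|.\]
\end{lem}

\begin{proof}
Put $t=\sqrt\mu$, $\Delta_a=(d_{\hat a}(y)-d_{\hat a}(x))/|xy|$ and $m=\max_i\Delta_{a_i}^+$.
If $|xy|\ge t$, then \eqref{eq:span} gives $1\le C(m+t)$, and we are done.

Otherwise let $z=R_t(x,y)$.
Lemma \ref{lem:rad} gives $d_{\hat a_i}(z)-d_{\hat a_i}(x)\le tm+Ct^2$.
Applying \eqref{eq:span} to $\pi(x)$ and $\pi(z)$, we get $|xz|\le Ct(m+t)$.
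Now Lemma \ref{lem:rad} for $\hat a$ gives
\[\Delta_a\ge-|xz|/t-Ct\ge-C(m+t).\]
In particular $-\Delta_{a_i}\le C(m+t)$ for all $i$.
So the same argument with $x$ and $y$ exchanged gives $-\Delta_a\ge-C(m+t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
Given $p\in X$, choose $a_0,\dots,a_k$ and $\varepsilon>0$ with $\tilde\angle a_ixa_l>\pi/2+\varepsilon$ for $i\ne l$ and all $x$ in a small neighborhood $V$ of $p$.
If \eqref{eq:span} failed for $x\ne y$, then $\cos\tilde\angle a_iyx\le c+C|xy|$ for all $i$.
For small $c$ and $V$, this contradicts (R3) in $\Sigma_y$.
So \eqref{eq:span} holds.

Put $\varphi=(d_{a_1},\dots,d_{a_k})$.
Both $\varphi$ and $\hat\varphi$ are $(c,0)$-regular.
By (R2) and Theorem \ref{thm:pert}, $\varphi$ is open and (C3) holds.
Any two points can be named $x$ and $y$ so that the term $i=0$ in \eqref{eq:span}, or in Lemma \ref{lem:vert}, is nonpositive.
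This gives (C1) and (C2).
Thus $\varphi$ is a stable chart, and Theorem \ref{thm:con} applies.
\end{proof}

\section{Charts on surfaces}\label{sec:surf}

Let $X$ be as in Theorem \ref{thm:surf} and fix $p\in X$.
By Theorem \ref{thm:con}, it suffices to find a stable chart around $p$.

\subsection{The chart}

Since $\Sigma_p$ has length $>\pi$, for some $N\ge5$ and $\varepsilon>0$ there are points $a_1,\dots,a_N$, joined to $p$ by unique shortest paths, such that
\[\tilde\angle a_ixa_l>\theta:=(\pi+\varepsilon)/(N-1)\qquad(i\ne l)\]
for all $x$ in the closure of a small disk $V_0$ around $p$.
For $y\in V_0$, the directions $a_i'$ do not fit into an arc of length $\pi+\varepsilon$ of the circle $\Sigma_y$, which has length at most $2\pi$.
So every direction makes an angle $>\pi/2+\varepsilon/2$ or $<\pi/2-\varepsilon/2$ with some $a_i'$; more precisely, the open arc of radius $\pi/2-\varepsilon/2$ about any direction contains some $a_i'$.
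Applying this to the direction from $y$ to $x$, we obtain \eqref{eq:span} on $V_0$, if $V_0$ is small.

Identify $V_0$ topologically with $\R^2$ so that initial segments of the paths $pa_i$ are straight, and number the $a_i$ in cyclic order.
With $\zeta=e^{2\pi\sqrt{-1}/N}$, define $\ell:\R^N\to\mathbb C=\R^2$ and $\varphi$ by
\[\ell(\Delta)=\sum_i\zeta^i\Delta_i,\qquad\varphi=\ell\circ(d_{a_1},\dots,d_{a_N}).\]
Write $u=(d_{\hat a_1},\dots,d_{\hat a_N})$, so that $\hat\varphi=\ell\circ u$.

\begin{lem}\label{lem:cross}
There is a neighborhood $V\Subset V_0$ of $p$ with the following property.
Let $x,y\in\hat V$ and $\Delta=u(y)-u(x)$.
If $i_1,i_2,i_3,i_4$ are distinct and in cyclic order, then
\[\min\{\Delta_{i_1},\Delta_{i_3}\}\le\max\{\Delta_{i_2},\Delta_{i_4}\}+o(1)|xy|.\]
\end{lem}

\begin{proof}
Fix a small $r>0$.
Let $\alpha:[-r,r]\to M$ consist of initial segments of shortest paths from $x$ to $\hat a_{i_1}$ and $\hat a_{i_3}$.
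Define $\beta$ in the same way from $y$, $\hat a_{i_2}$ and $\hat a_{i_4}$.
We claim that there are $z$ on $\alpha$ and $w$ on $\beta$ with
\[e:=|u(z)-u(w)|\le o(1)|zw|.\]
This is clear if the curves meet.
Otherwise put $t=\sqrt\mu$ and consider the continuous map
\[[-r,r]^2\to\R^2,\qquad(s_1,s_2)\mapsto\pi\bigl(R_t(\alpha(s_1),\beta(s_2))\bigr)-\pi(\alpha(s_1)).\]
If $V$ is small, $\pi\circ\alpha$ and $\pi\circ\beta$ are uniformly close to two broken lines crossing at $p$.
On the boundary of the square the map equals $\pi(\beta(s_2))-\pi(\alpha(s_1))$, and so it has winding number $\pm1$.
Hence it has a zero.
For the corresponding points, $R_t(z,w)$ is within $\mu$ of $z$.
Thus $|zw|<t$, and Lemma \ref{lem:rad} gives $u_i(z)-u_i(w)\le Ct|zw|$ for all $i$.
Lemma \ref{lem:vert} proves the claim.

Say $z$ lies on the path to $\hat a_i$ and $w$ on the path to $\hat a_l$.
Along the path to one of these points, the distance from the other decreases at a rate at most $\cos\theta$.
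Therefore
\[\Delta_i\le e-|xz|+|yw|\cos\theta,\qquad-\Delta_l\le e-|yw|+|xz|\cos\theta.\]
Since $e\le o(1)(|xz|+|yw|+|xy|)$, adding these gives $\Delta_i-\Delta_l\le o(1)|xy|$.
\end{proof}

Suppose $\Delta\in\R^N$ satisfies the inequalities of Lemma \ref{lem:cross} with no error.
Then the sets $\{i\mid\Delta_i>s\}$, for $\min\Delta<s<\max\Delta$, are nested proper arcs of $\mathbb Z/N$.
The sums of $\zeta^i$ over these arcs have modulus at least $1$.
Their arguments lie in an interval of length $\pi-2\pi/N$, since all the arcs contain one fixed index and omit another.
Integrating over $s$, we obtain
\[|\ell(\Delta)|\ge\sin(\pi/N)(\max\Delta-\min\Delta).\]
By compactness, this holds for $\Delta=u(y)-u(x)$ up to an error $o(1)|xy|$.
One of $(\max\Delta)^+$ and $(-\min\Delta)^+$ is at most $\max\Delta-\min\Delta$.
So Lemma \ref{lem:vert} gives
\begin{equation}\label{eq:fourier}
|u(x)-u(y)|\le C|\hat\varphi(x)-\hat\varphi(y)|+o(1)|xy|\qquad(x,y\in\hat V).
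\end{equation}
With Lemma \ref{lem:vert}, this proves (C2).
Passing to the limit and using \eqref{eq:span} and invariance of domain, we get (C1).
We shrink $V$ slightly, and it remains to prove (C3).

\subsection{Blow-ups}

A \emph{blow-up} is a pointed limit $(Y,o,\bar u)$, along a subsequence, of $(r_j^{-1}M_j,x_j,(u-u(x_j))/r_j)$, where $x_j\in\hat V$ and $r_j\to0$.
Put $\bar\varphi=\ell\circ\bar u$.
By a diagonal argument, tangent cones of blow-ups, and limits of the tangent cones $T_{x_j}M_j$, are blow-ups.
We have the following properties.
\begin{enumerate}
\item[(B1)] For each $i$ there is a ray from $o$ along which $\bar u_i$ has slope $-1$ and the other components have slope $\ge-\cos\theta$.
\item[(B2)] If all components of $\bar u(x)-\bar u(y)$ are nonnegative, then $\bar u(x)=\bar u(y)$ (Lemma \ref{lem:vert}).
\item[(B3)] $\bar u=\Psi\circ\bar\varphi$ for a Lipschitz map $\Psi:\bar\varphi(Y)\to\R^N$ (by \eqref{eq:fourier}).
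\end{enumerate}

\begin{lem}\label{lem:split}
Suppose $\Pi=\bar u(Y)\cup-\bar u(Y)$ is a linear subspace.
Then $\bar u_i=-\langle e_i,\cdot\rangle$ for distinct unit vectors $e_i$ in the maximal Euclidean factor of $Y$.
In particular $\bar u(Y)=\Pi$ and $\bar\varphi(Y)=\R^2$.
The $e_i$ positively span a plane.
\end{lem}

\begin{proof}
Let $x$ be the point at distance $s$ on the ray in (B1).
By Lemma \ref{lem:rad} there is $z$ with $|oz|\le s$ and $\bar u(z)\le-\bar u(x)$ componentwise.
By (B2), $\Pi$ contains no nonzero vector with nonpositive components, so equality holds.
Letting $s\to\infty$, we get a line along which $\bar u_i$ has unit slope.
As $\bar u_i$ is $1$-Lipschitz, it is the coordinate of the corresponding splitting of $Y$.
The $e_i$ are distinct by (B1), so they span a space of dimension at least $2$.
The remaining assertions follow from (B3) and (B2).
\end{proof}

\begin{lem}\label{lem:open}
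The map $\hat\varphi$ is $c$-open on $\hat V$.
Hence $\bar\varphi$ is surjective for every blow-up.
\end{lem}

\begin{proof}
It suffices to find, at each point and for each unit vector $e\in\R^2$, a direction with $\langle\hat\varphi'(\xi),e\rangle>c$ (see \cite[5.5]{F1}).
If this fails, some blow-up is a cone with $\bar u$ homogeneous and $\langle\bar\varphi,e\rangle\le0$.
Among these, and all $e$, choose $Y=\R^d\times Y'$ with $d$ maximal such that $\bar u$ is the sum of a linear map on $\R^d$ and a map on the cone $Y'$.

Suppose $\bar\varphi(\R^d)=0$.
Then $Y'$ is not a point.
The maximum of $\langle\bar\varphi,e\rangle$ over the unit vectors of $Y'$ is nonpositive for $e$ and nonnegative for $-e$.
After rotating $e$, it equals $0$.
The tangent cone at a maximum point splits off the radial line as well, contradicting the maximality of $d$.

So $\bar\varphi(\R^d)=e^\perp$, and $\bar\varphi(Y)$ is this line or a half-plane.
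On this set $\Psi$ is homogeneous and additive along $e^\perp$, so it is the restriction of a linear map.
Lemma \ref{lem:split} then gives $\bar\varphi(Y)=\R^2$, a contradiction.
\end{proof}

Near almost every fiber of a blow-up, $\hat\varphi$ is close to a regular map.

\begin{lem}\label{lem:gen}
Let $Y$ be a blow-up, let $\Psi$ be differentiable at $v$, and put $F=\bar\varphi^{-1}(v)$.
There are linear forms $B_0,B_1,B_2$ on $\R^N$ with nonnegative coefficients such that $J=(B_1,B_2)\circ d_v\Psi$ is invertible and the following holds.
Put $b_i=B_i\circ u$.
If $y_j\in r_j^{-1}M_j$ converges to a point of $F$, then
\begin{enumerate}
\item $\langle b_i,b_l\rangle_{y_j}\le-1/2+o(1)$ for $i\ne l$;
\item $J\circ\hat\varphi-(b_1,b_2)$ is $o(1)$-Lipschitz on a neighborhood of $y_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Pi$ be the image of $d_v\Psi$.
It is a plane, since $\ell\circ\Psi=\id$.
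For $y\in F$, the differential of $\bar u$ maps $T_yY$ onto $\Pi$ by Lemma \ref{lem:open}.
So Lemma \ref{lem:split} applies to $T_yY$.
The linear relations among the resulting $e_i$ are given by $\Pi^\perp$.
Since $N\ge5$, three of these unit vectors are pairwise independent.
A quadratic form on a plane is determined by its values on three such vectors, so the products $\langle e_i,e_l\rangle$ do not depend on $y$.
Choose $B_0,B_1,B_2$ so that the corresponding combinations of the $e_i$ are unit vectors at mutual angles $2\pi/3$.
Then $J$ is invertible.

Let $y_j\to y$.
Shortest paths from $y_j$ to $\hat a_i$ subconverge to rays with direction $e_i$.
The lower semicontinuity of angles gives (1).

The components of $J\circ\ell-(B_1,B_2)$ vanish on $\Pi$.
As the $e_i$ span positively, each is a difference of two forms $B$ that vanish on $\Pi$ and have nonnegative coefficients.
For such a form, $B\circ\bar u$ has zero differential at $y$.
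Given $\nu>0$, the rescaled $B\circ u$ therefore has oscillation at most $\nu\rho$ on $B(y_j,2\rho)$, for some $\rho>0$ and large $j$.
By Lemma \ref{lem:rad} with $t=\rho r_j$, its difference quotients on $B(y_j,\rho/2)$ are at least $-2\nu$.
By symmetry they are at most $2\nu$.
This proves (2).
\end{proof}

\subsection{Perturbations of the chart}

The case $m=0$ of the next proposition, with Lemma \ref{lem:open}, gives (C3).
It thus completes the proof of Theorem \ref{thm:surf}.

\begin{prop}
For all $m\ge0$ and $\varepsilon>0$ there is $\delta>0$ such that the following holds for large $j$.
Let $\psi=(d_{p_1},\dots,d_{p_m})$ be $(\varepsilon,\delta)$-regular on an open set $U\subset\hat V$, with $\langle u_i,\psi_l\rangle<\delta$ for all $i$, $l$.
Then every family $\delta$-near $(\hat\varphi,\psi)$ on $U$ is submersive.
\end{prop}

\begin{proof}
We use reverse induction on $m$.
There is nothing to prove for $m>n$.
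Suppose that, along a subsequence, there are counterexamples $f$ with $\delta=\delta_j\to0$.
We may take $U$ as small as we like.

\emph{Step 1: fibers that are not cones.}
By \eqref{eq:fourier}, if $|\hat\varphi(x)-\hat\varphi(s)|\le\eta|xs|$, then $|u(x)-u(s)|\le C\eta|xs|$.
So Lemma \ref{lem:conical}, applied to the components of $u$ and $\psi$, and the induction hypothesis give (H) for $(\hat\varphi,\psi)$, with $\eta$ independent of $j$.

Take $(q,v_0)$ as in Lemma \ref{lem:baire}(4), with $v_0$ very small.
Choose $s\in S_0$ with $f_q(s)$ nearest to $v_0$ in the Euclidean metric.
Let $O$ be the open Euclidean ball about $v_0$ with $f_q(s)\in\partial O$.
It misses $f_q(S_0)$.
By Lemma \ref{lem:baire}(1),(3), the set $f_q^{-1}(w)\cap\bar B(s,2R)$ is not a cone for any $w\in O$.
By (H) and Theorem \ref{thm:sieb}, the sets
\begin{equation}\label{eq:notcone}
f_q^{-1}(w)\cap\bar B(s,r),\qquad2|w-f_q(s)|/\eta<r\le2R,
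\end{equation}
differ from each other by cylinders.
So none of them is a cone.
We shall contradict this.

\emph{Step 2: a concave function.}
Pass to a subsequence along which $T_sM$ converges to a cone $Y$, and the differentials of $u$ and $\psi$ converge to $\bar u$ and $\bar\psi$.
Then $Y$ is a blow-up.
Let $\Xi$ be the set of unit vectors with $\bar u=0$ and $\bar\psi=0$.
Let $\Gamma$ be the set of unit vectors on which all $\bar\psi_l$ are positive.
It is open and nonempty.

We claim that $|\xi\gamma|\le\pi/2$ for $\xi\in\Xi$ and $\gamma\in\Gamma$.
Otherwise take $p_{m+1}$ in the interior of a shortest path from $s$ whose direction converges to $\xi$.
Near $s$, the map $(\psi,d_{p_{m+1}})$ satisfies the hypotheses for $m+1$, with a fixed $\varepsilon'>0$ and with $\delta=o(1)$.
By induction $s\notin S$, which is false.

Since $\Gamma$ is open, each $\xi\in\Xi$ makes an acute angle with some $\gamma\in\Gamma$.
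By compactness, some finite average $\bar\beta$ of functions $-\langle\gamma,\cdot\rangle$, $\gamma\in\Gamma$, is negative on $\Xi$.
By (R4) there are admissible functions $\beta$ on $M$ whose differentials at $s$ converge to $\bar\beta$, which satisfy $\langle\beta,\psi_l\rangle<-c$ near $s$, and which are as concave near $s$ as we wish.

\emph{Step 3: comparison with a regular map.}
We may assume that the tangent half-spaces of $O$ at $f_q(s)$ converge.
By Rademacher's theorem, the interior of the limit contains a point $(v,v')\in\R^2\times\R^m$ such that $\Psi$ is differentiable at $v$.
Take $F$, $b_i$ and $J$ from Lemma \ref{lem:gen}.
For a large constant $A$, put
\[h=\beta+Ab_0,\qquad g=(b_1,b_2,\psi),\qquad\tilde g=g+\sqrt{\delta_j}\,(h,\dots,h).\]
Choose $\beta$ so that $h$ and all $\tilde g_i$ are strictly concave near $s$.
Then choose $r_j\to0$ so fast that $(r_j^{-1}M,s)\to(Y,o)$, the rescaled functions converge to the limits of their differentials, and the neighborhoods of $s$ just mentioned exhaust $Y$.
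We also arrange that $f_q(s)+r_j(v,v')\in O$.
From now on, distances and functions are divided by $r_j$, and functions are normalized to vanish at $s$.
Thus $f_q\to(\bar\varphi,\bar\psi)$.

By Lemma \ref{lem:gen}(1), on a definite neighborhood of each point of $F$ we have $\langle h,g_i\rangle<-c$ and $\langle g_i,g_l\rangle<C\delta_j$ for $i\neq l$, with $c$ independent of the point.
By (R2), $g$ and $\tilde g$ are $(c,o(1))$-regular and uniformly open there.
Moreover, the components of $(\tilde g,h)$ have pairwise negative scalar products there.

Since $J$ is invertible, $F$ is locally a level set of the limit of $(b_1,b_2)$.
So $\bar\psi|_F$ is uniformly open, hence surjective, and $Z=F\cap\bar\psi^{-1}(v')$ is nonempty.
The asymptotic directions of $Z$ lie in $\Xi$.
On $Z$, the limit $\bar h$ of $h$ differs from $\bar\beta$ by a constant, so its superlevel sets in $Z$ are compact.
Add a constant to $h$ so that $\max_Z\bar h=0$.
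Choose $R_1>2|(v,v')|/\eta$, then $t_0>1$, and then $R_2>R_1$, so that within $Z$
\begin{equation}\label{eq:nest}
\{\bar h\ge-1\}\subset B(o,R_1),\quad\bar B(o,R_1)\subset\{\bar h>-t_0\},\quad\{\bar h\ge-t_0\}\subset B(o,R_2).
\end{equation}

Let $w^*$ be the value on $Z$ of the limit of $g$, and consider the family
\[f^\lambda=(1-\lambda)(J\oplus\id)\bigl(f_q-(v,v')\bigr)+\lambda(\tilde g-w^*),\qquad\lambda\in[0,1].\]
The limit of its first two components is $J(\bar\varphi-v)$, up to a term of smaller order than $|\bar\varphi-v|$.
Fix a small $\rho_0>0$, and let $Z^\lambda$ be the zero set of $f^\lambda$ in $\bar B(s,R_2)\cap\{|\hat\varphi-v|\le\rho_0\}$.
Then $Z^\lambda$ is within $o(1)$ of $Z$, and $Z^0=f_q^{-1}(v,v')\cap\bar B(s,R_2)$.

By Lemma \ref{lem:gen}(2), $f^\lambda$ is locally $o(1)$-near $g$ along $Z^\lambda$.
So it is submersive there, by Theorem \ref{thm:pert}.
By openness, near a maximum point of $\bar h|_Z$ there is a point of $Y$ at which $\bar h>-1/4$ and the limit of each $g_i$ exceeds $w_i^*$.
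By concavity, moving toward a lift of this point increases $h$ and all $g_i$ at a definite rate, at every point of $Z^\lambda\cap\{h\le-1/2\}$.
Thus $(g,h)$ is $(c,o(1))$-regular along that set, and $(f^\lambda,h)$ is submersive there.

Put $C^\lambda(t)=Z^\lambda\cap\{h\ge-t\}$ for $1\le t\le t_0$, with boundary given by $h=-t$.
By Theorem \ref{thm:sieb}, the pairs $C^0(1)$ and $C^1(1)$ are homeomorphic, and $C^0(t_0)$ is $C^0(1)$ with a cylinder attached.
The set $C^1(1)$ is nonempty, by the openness of $\tilde g$.
Let $x^*$ be a maximum point of $h$ on it.
At any other point of $C^1(1)$, the direction to $x^*$ increases $h$ and all $\tilde g_i$, by strict concavity.
So $(\tilde g,h)$ is submersive there by (R1).
Hence $x^*$ is the only maximum point, and $C^1(1)$ is a cone.
So is $C^0(1)$.

\emph{Step 4: conclusion.}
Put $\mathcal N_i=Z^0\cap\bar B(s,R_i)$.
By \eqref{eq:nest},
\[C^0(1)\subset\mathcal N_1\subset C^0(t_0)\subset\mathcal N_2,\]
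where each set lies in the interior of the next and all boundaries are bicollared in the fiber.
We finish with Mazur's infinite repetition argument (cf.\ \cite{Kw}).
Let $\mathcal A$, $\mathcal B$, $\mathcal A'$ be the cobordisms between consecutive boundaries.
The compositions $\mathcal{AB}$ and $\mathcal{BA}'$ are cylinders, so $\mathcal A\cong\mathcal{ABA}'\cong\mathcal A'$, and $\mathcal{BA}$ is a cylinder.
The complement in $\mathcal N_1$ of the vertex of $C^0(1)$ is therefore
\[\cdots(\mathcal{AB})(\mathcal{AB})\mathcal A=\cdots(\mathcal{BA})(\mathcal{BA})\cong\partial\mathcal N_1\times(-\infty,0].\]
So $\mathcal N_1$ is a cone.
But it is one of the sets \eqref{eq:notcone}, a contradiction.
\end{proof}

\end{document}
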